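\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BV}{\mathbb V}
\newcommand{\CA}{\mathcal A}
\newcommand{\CI}{\mathcal I}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\tU}{\widetilde U}
\newcommand{\one}{\mathbf 1}
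\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\HH}{\on{HH}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Conn}{\on{Conn}}
\newcommand{\LS}{\on{LocSys}}

\begin{document}

\title{The derived center of an affine Kac-Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\ssec{}

Fix a simple complex Lie algebra $\fg$ of rank $r$, with exponents
$m_1,\dots,m_r$ and dual Coxeter number $h^\vee$. Let $(\cdot,\cdot)$ be
the invariant form for which the long roots have square length $2$, and put
$\fl=\fg((t))$. The affine algebra $\hat\fg=\fl\oplus\BC\one$ has the
bracket
$$[x,y]+\omega(x,y)\one,\qquad \omega(x,y)=\on{Res}\,(x',y)\,dt,\qquad
x,y\in\fl .$$
A $\hat\fg$-module is \emph{smooth} if each of its vectors is killed by
some $t^n\fg[[t]]$. It has \emph{level} $k\in\BC$ if $\one$ acts by $k$.
We write $\CA_k$ for the abelian category of all smooth modules of level
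$k$, with no integrability or finiteness conditions. These are the
discrete modules over the completed enveloping algebra $\tU_k$.

The center of $\CA_k$, that is, the center of $\tU_k$, is well understood.
It equals $\BC$ unless $k$ is the critical level $k_c=-h^\vee$. At $k=k_c$
it is the algebra $\fZ$ of functions on the ind-scheme $\on{Op}$ of
${}^L\fg$-opers on the punctured disc, by the theorem of B.~Feigin and
E.~Frenkel (see \cite{FF} and \cite{Fr}, Sect.~4.3). The center is the
degree zero part of the \emph{derived center}, the Hochschild cohomology
$\HH^\bullet(\CA_k)$ of W.~Lowen and M.~Van den Bergh \cite{LV1}, which
also controls the deformations of $\CA_k$. The problem addressed here is to
determine the whole derived center.

The closest earlier results concern individual modules, or symbols of
bounded order. E.~Frenkel and C.~Teleman \cite{FT1} identified the
self-extensions of the critical vacuum and Verma modules with differential
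forms on spaces of opers. For the vacuum module, the degree one case is
also proved in \cite{FG}. S.~Fishel, I.~Grojnowski and C.~Teleman
\cite{FGT} computed the cohomology of current algebras with coefficients in
each symmetric power of the coadjoint representation. There is also a
cohomology theory of the affine vertex algebra, built from local cochains
(see \cite{BDK}). As far as we know, the groups $\HH^i(\CA_k)$ with $i>0$
have not been determined in the literature.

Let $LG$ be the space of continuous free loops in the simply connected
group with Lie algebra $\fg$. The main result is the following.

\begin{thm} \label{main}
For every $k\neq k_c$ there is an isomorphism of graded algebras
$$\HH^\bullet(\CA_k)\simeq H^\bullet(LG,\BC)=
\BC[u_1,\dots,u_r]\otimes\Lambda[v_1,\dots,v_r],$$
where $\deg u_i=2m_i$ and $\deg v_i=2m_i+1$.
\end{thm}

Thus the answer is the same at irrational, positive and negative levels.
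The proof gives the critical level as well. Let $\Omega^\bullet$ be the
graded algebra of differential forms on $\on{Op}$.

\begin{thm} \label{critical}
There is an isomorphism of graded $H^\bullet(LG,\BC)\otimes\fZ$-modules
$$\HH^\bullet(\CA_{k_c})\simeq H^\bullet(LG,\BC)\otimes\Omega^\bullet .$$
\end{thm}

In low degrees these theorems have the following meaning.

\begin{cor} \label{low}
\hfill

\noindent{\em (1)} For $k\neq k_c$, all continuous derivations of $\tU_k$
are inner. For $k=k_c$, the quotient of the space of continuous derivations
by the inner ones is $\Omega^1$.

\noindent{\em (2)} For $k\ne k_c$, every flat deformation of the abelian
category $\CA_k$ over $\BC[\epsilon]/\epsilon^2$ is equivalent to the
category of smooth modules of level $k+a\epsilon$, for a unique $a\in\BC$.
\end{cor}

There is also a quasi-classical statement. Let $G$ be any connected group
with Lie algebra $\fg$. Let $\LS_G$ be the moduli space of de Rham
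$G$-local systems on the formal punctured disc, which is the base of the
local geometric Langlands correspondence (see \cite{Fr,Ra}).

\begin{thm} \label{locsys}
We have $R\Gamma(\LS_G,\CO)=\BC$.
\end{thm}

\ssec{}

It is useful to compare with the finite-dimensional case. There
$\HH^\bullet(U(\fg))=H^\bullet(\fg,U(\fg))$ for the adjoint action, and
complete reducibility turns this into $H^\bullet(\fg)\otimes Z(U(\fg))$.

The first step survives: we will show that $\HH^\bullet(\CA_k)$ is the
continuous cohomology $H^\bullet(\fl,\tU_k)$. The second step does not.
Nor can one simply pass to symbols and quote \cite{FGT}, because the PBW
filtration does not exhaust $\tU_k$. It does exhaust the quotients
$\BV_n$ of $\tU_k$ by the standard open left ideals, but the adjoint
action of $\fl$ does not descend to them. We get around this in two steps.

\medskip

First we work with the subalgebra $\fg[[t]]$, which does act on $\BV_n$.
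Differentiating the commutator with a central element with respect to the
level produces a $1$-cocycle. This is the construction behind the
renormalized enveloping algebra of \cite{BD}, and we use it in the form
given in \cite{FG}, Sect.~8. Products of these cocycles account for all
the cohomology at the critical level. Away from it, they cancel against the
central elements through the de Rham differential. This mechanism is due to
Frenkel and Teleman \cite{FT1,FT2}. For $\BV_n$ the cancellation is
incomplete, and a polynomial algebra on $r(n+1)$ generators remains. An
inequality between weight and order shows that it disappears in the limit
over $n$.

\medskip

Then we pass to $\fl$ by a general criterion, Theorem~\ref{criterion},
which allows one to test a description of $H^\bullet(\fl,M)$ on the Iwahori
subalgebra. Its proof uses one minimal parahoric subalgebra at a time, as
in M.~Demazure's proof of Bott's theorem \cite{De}. Each of these
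subalgebras preserves its own basis of open left ideals of $\tU_k$, and no
common basis is needed.

\ssec{Contents}

In Sect.~\ref{s:hoch} we express the derived center as Lie algebra
cohomology. In Sect.~\ref{s:arcs} we compute the cohomology of $\fg[[t]]$
with coefficients in $\BV_n$. In Sect.~\ref{s:loops} we deduce Theorems
\ref{main} and \ref{critical} from Theorem~\ref{criterion} and
Proposition~\ref{trivial}, which are proved in Sect.~\ref{s:proofs}.
Corollary~\ref{low} and Theorem~\ref{locsys} are proved in
Sect.~\ref{s:appl}.

\ssec{Conventions}

We put $\fl_{\geq n}=t^n\fg[[t]]$, $\fl_{>n}=\fl_{\geq n+1}$ and
$\fk=\fg[[t]]$. For $n\geq0$ we set
$$U_k=U(\hat\fg)/(\one-k),\qquad \BV_n=U_k/U_k\fl_{>n},\qquad
\tU_k=\varprojlim\BV_n .$$
The kernel of $\tU_k\to\BV_n$ is a left ideal, denoted $I_n$. The word
\emph{order} refers to the PBW filtration $\BV_n^{\leq a}$, and
$\tU_k^{\leq a}=\varprojlim\BV_n^{\leq a}$. The word \emph{weight} refers
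to the grading in which $\fg t^j$ has weight $j$. By the PBW theorem,
\begin{equation} \label{bound}
\BV_n^{\leq a}\ \text{ has no non-zero vectors of weight }>na .
\end{equation}

A \emph{topological module} over an open subalgebra $\fa\subset\fl$ is a
complete separated linearly topologized vector space $M$ with a jointly
continuous action. An example is $\tU_k$ with the adjoint action of $\fl$.
We denote by $C^\bullet(\fa,M)$ the Chevalley complex of continuous
cochains, and by $H^\bullet(\fa,M)$ its cohomology. Continuity of a cochain
means the following: after we restrict it to $\fa\cap\fl_{\geq-s}$ and
reduce it modulo an open subspace of $M$, it vanishes whenever one argument
lies in $\fl_{>n}$, for some $n$.

A \emph{tower} is an inverse sequence of complexes $K_n$ with surjective
transition maps. It gives Milnor's exact sequence
\begin{equation} \label{milnor}
0\to{\varprojlim}^1H^{q-1}(K_n)\to H^q(\varprojlim K_n)\to
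\varprojlim H^q(K_n)\to0 .
\end{equation}
The outer terms vanish if the system $H^\bullet(K_n)$ is \emph{essentially
zero}, i.e., if each of its terms receives the zero map from a later one.
Hence a map of towers induces a quasi-isomorphism of the limits whenever
the cohomology of its cones is essentially zero.

\section{The derived center as Lie algebra cohomology} \label{s:hoch}

\ssec{}

In this section $k$ is arbitrary, and $\BV_n$ is regarded as a left module.
The category $\CA_k$ is a Grothendieck category with generators $\BV_n$,
and $\Hom_{\CA_k}(\BV_n,N)=N^{\fl_{>n}}$. Let $\CI$ be the full subcategory
of injective objects. For an $\CI$-bimodule $X$, the Hochschild complex
has the terms
$$\mathbf C^p(\CI,X)=\prod_{J_0,\dots,J_p}\Hom_\BC\bigl(\CI(J_{p-1},J_p)
\otimes\dots\otimes\CI(J_0,J_1),\,X(J_0,J_p)\bigr),$$
the product being formed in a larger universe. By \cite{LV1}, Theorem~6.6,
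the algebra $\HH^\bullet(\CA_k)$ is the cohomology of
$\mathbf C^\bullet(\CI,\CI)$.

\begin{prop} \label{comparison}
There is an isomorphism of graded algebras
$\HH^\bullet(\CA_k)\simeq H^\bullet(\fl,\tU_k)$.
\end{prop}

For $M,N\in\CA_k$, the space $\Hom_\BC(M,N)$, with the topology of
pointwise convergence, is a topological $\fl$-module. Put
$$\CR^\bullet(M,N)=C^\bullet(\fl,\Hom_\BC(M,N)).$$
Cup product and composition make these complexes into a DG category, and
$H^0\CR^\bullet(M,N)=\Hom_{\CA_k}(M,N)$. We have
$\CR^q(M,N)=\Hom_\BC(M,T^q(N))$, where $T^q(N)$ is the space of continuous
alternating $q$-linear maps from $\fl$ to the discrete space $N$. The
functor $T^q$ is exact, like any additive functor on vector spaces.

\begin{lem} \label{acyclic}
If $J$ is injective, then $H^q\CR^\bullet(M,J)=0$ for all $M\in\CA_k$ and
$q>0$.
\end{lem}

\begin{proof}
Suppose first that $M=\BV_n$. Put $\fa=\fl_{>n}$ and $V=\fl/\fa$. Let
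$F^p$ consist of the cochains $c$ such that $c(x_1,\dots,x_q)(v)=0$
whenever $v\in\BV_n^{\leq a}$, at most $b$ of the $x_i$ lie outside $\fa$,
and $a+b<p$. This is a decreasing filtration by subcomplexes. It is
complete, since no continuity in $v$ is required. The quotient
$F^p/F^{p+1}$ is the total complex of
$$C^\bullet\Bigl(\fa,\ \Hom_\BC\bigl(\bigoplus_{a+b=p}
\Lambda^bV\otimes\Sym^aV,\ J\bigr)\Bigr),$$
the second differential being dual to the Koszul differential. For $p>0$
the Koszul complex is contracted by $1/p$ times the de Rham differential,
which commutes with $\fa$. Hence $F^1$ is acyclic by \eqref{milnor}, and
$\CR^\bullet(\BV_n,J)$ is quasi-isomorphic to
$$F^0/F^1=C^\bullet(\fa,J)=
\varinjlim_m C^\bullet\bigl(\fa/\fl_{>m},\,J^{\fl_{>m}}\bigr).$$
The $\fa/\fl_{>m}$-module $J^{\fl_{>m}}$ is injective, because the
induction functor $U_k\otimes_{U(\fa)}-$ is exact and takes
$\fa/\fl_{>m}$-modules to smooth modules. This proves the lemma for
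$M=\BV_n$, and therefore for direct sums of such modules.

In general, choose an exact sequence $0\to M'\to P\to M\to0$ with $P$ such
a direct sum. The map $\Hom_{\CA_k}(P,J)\to\Hom_{\CA_k}(M',J)$ is onto. The
long exact sequence gives $H^1\CR^\bullet(M,J)=0$ and
$H^{q+1}\CR^\bullet(M,J)=H^q\CR^\bullet(M',J)$ for $q\geq1$. We conclude by
induction on $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}]
Consider the first quadrant double complex
$D^{p,q}=\mathbf C^p(\CI,\CR^q)$. Its total complex is a DG algebra, and we
have homomorphisms of DG algebras
\begin{equation} \label{zigzag}
\mathbf C^\bullet(\CI,\CI)\longrightarrow\on{Tot}D\longleftarrow
C^\bullet(\fl,\tU_k).
\end{equation}
The left one is a quasi-isomorphism by Lemma~\ref{acyclic}. The right one
comes from the action of $\tU_k$ on smooth modules. It suffices to show
that each row $D^{\bullet,q}$ is a resolution of $C^q(\fl,\tU_k)$.

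For linear functors $X,Y$ from $\CI$ to vector spaces, let $B(X,Y)$ be the
bar complex computing $\Ext^\bullet(X,Y)$. Then $D^{\bullet,q}=B(f,T^q)$,
where $f$ is the forgetful functor. It is the union of the subfunctors
$f_n=\Hom_{\CA_k}(\BV_n,-)$, so $D^{\bullet,q}$ is the limit of the tower
$B(f_n,T^q)$.

An injective resolution $\BV_n\to J^\bullet$ yields a resolution of $f_n$
by the representable functors $\CI(J^\bullet,-)$. By the Yoneda lemma,
$\Ext^p(f_n,T^q)=H^p(T^q(J^\bullet))$. This is $T^q(\BV_n)$ for $p=0$ and
zero for $p>0$. The maps $T^q(\BV_{n+1})\to T^q(\BV_n)$ are surjective. By
\eqref{milnor}, the only cohomology of the row is
$\varprojlim T^q(\BV_n)=C^q(\fl,\tU_k)$, embedded by the action map.
\end{proof}

\section{Cohomology of $\fg[[t]]$} \label{s:arcs}

\ssec{}

From now on $\fk$ acts on $\BV_n$ by the \emph{adjoint} action. The
associated graded module is $\CO_n=\Sym(\fl/\fl_{>n})$. The pairing
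$\on{Res}\,(y,A)\,dt$ identifies it with the algebra of regular functions
of $A\in\fl_{\geq-n-1}$.

Let $P_1,\dots,P_r$ be homogeneous generators of the invariant polynomials
on $\fg$, with $\deg P_i=m_i+1$. For $x\in\fk$, let $\partial_x$ be the
derivative in the direction $x'$. Equivalently, $\partial_x$ is the
derivation of $\CO_n$ with $\partial_xy=\omega(x,y)$ for $y\in\fl$. Define
functions $P_{i,w}$ and $1$-cochains $Q_{i,w}$ by
$$P_i(A(t))=\sum_{w\in\BZ}P_{i,w}(A)\,t^{-w-m_i-1},\qquad
Q_{i,w}(x)=\partial_xP_{i,w}.$$
The function $P_{i,w}$ has weight $w$. Multiplication by $t^{n+1}$
identifies the $\fk$-modules $\fl_{\geq-n-1}$ and $\fk$. Under this
identification the strong Macdonald theorem, \cite{FGT}, Theorem~B, reads
as follows.

\begin{thm} \label{FGT}
The relative cohomology $H^\bullet(\fk,\fg;\CO_n)$ is the free graded
commutative algebra on the cocycles
$$P_{i,w},\quad w\leq n(m_i+1),\qquad\text{and}\qquad
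Q_{i,w},\quad w<nm_i .$$
\end{thm}

In particular, $H^\bullet(\fk,\fg;\BC)=\BC$.

\ssec{}

To compare different levels, we identify $\BV_n$ with
$\CO_n=\bigotimes_{j\leq n}\Sym(\fg t^j)$ as follows. We symmetrize each
factor, and multiply the factors so that $j$ increases from left to right.
This identification respects weights, orders, the action of $\fg$, and the
projections $\BV_{n+1}\to\BV_n$.

Let $x\cdot f$ denote the action of $x\in\fk$ on $f\in\CO_n=\gr\BV_n$. Then
the action on $\BV_n$ takes the form
\begin{equation} \label{action}
\on{ad}_k(x)f=x\cdot f+\bigl(k\,\partial_x+\beta(x)\bigr)f+\rho_k(x)f .
\end{equation}
Here $\beta(x)$ is homogeneous of degree $-1$ and independent of $k$, while
$\rho_k(x)$ lowers the order by at least $2$ and depends polynomially on
$k$.

To see this, work in $U(\hat\fg)/U(\hat\fg)\fl_{>n}\simeq\CO_n[\one]$ and
give $\one$ order $1$. On the associated graded space, $\on{ad}(x)$ is the
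derivation $f\mapsto x\cdot f+\one\,\partial_xf$. So for $f\in\CO_n$ of
degree $a$, the remaining terms have the form $\one^eg$ with $g\in\CO_n$ of
degree at most $a-1-e$. This gives \eqref{action}.

It will be convenient to allow $k=\infty$ in this section. By this we mean
that $\BV_n=\CO_n$, with $x$ acting by $f\mapsto x\cdot f+\partial_xf$.
This is the action of infinitesimal gauge transformations on functions of
the connection $d+A\,dt$.

\ssec{} \label{cocycles}

Let $k=k_c$. We use the Feigin-Frenkel theorem in the following form (see
\cite{FF} and \cite{Fr}, Sect.~4.3). There are central elements
$S_{i,w}\in\tU_{k_c}^{\leq m_i+1}$, $w\in\BZ$, such that $S_{i,w}$ has
weight $w$ and its symbol in every $\CO_n$ is $P_{i,w}$. Moreover,
$$\fZ=\varprojlim_n\ \BC[S_{i,w}:w\leq n(m_i+1)].$$

Using the above identification, regard $S_{i,w}$ as an element of the
completed enveloping algebra of level $k_c+\epsilon$ over
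$\BC[\epsilon]/\epsilon^2$. As in \cite{FG}, Sect.~8, define
$\theta_{i,w}:\fl\to\tU_{k_c}$ by
$$[x,S_{i,w}]=\epsilon\,\theta_{i,w}(x).$$
Since it is a coboundary divided by $\epsilon$, this is a continuous
$1$-cocycle. It vanishes on $\fg$, whose action does not depend on the
level. For $x\in\fg t^j$, the element $\theta_{i,w}(x)$ has weight $w+j$
and order at most $m_i+1$. If $j\geq1$, then by \eqref{action} it has order
at most $m_i$, with symbol $Q_{i,w}(x)$. Therefore \eqref{bound} implies
\begin{equation} \label{vanishing}
\begin{aligned}
S_{i,w}&\in I_n &&\text{if } w>n(m_i+1),\\
\theta_{i,w}(\fk)&\subset I_n &&\text{if } w\geq nm_i,\\
\theta_{i,w}(\fl_{\geq-s})&\subset I_n &&\text{if } w>n(m_i+1)+s .
\end{aligned}
\end{equation}

Introduce variables $z_{i,w}$, and set
$$\Omega_n^\bullet=\BC[z_{i,w}:w\leq n(m_i+1)]\otimes
\Lambda[dz_{i,w}:w<nm_i].$$
The transition maps send the extra generators to zero. This inverse system
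interlaces with the system of all differential forms on the schemes
$\on{Spec}\Omega^0_n$, which exhaust $\on{Op}$. Hence
$\Omega^q=\varprojlim\Omega_n^q$. We regard $\Omega^\bullet$ and
$\Omega_n^\bullet$ as complexes with \emph{zero} differential.

Choose a total order on the pairs $(i,w)$ along which $w/m_i$ does not
decrease. For pairs $a_1<\dots<a_q$ and a polynomial $f$, define a cocycle
$$\phi\bigl(f(z)\,dz_{a_1}\wedge\dots\wedge dz_{a_q}\bigr)=
f(S)\,\theta_{a_1}\cup\dots\cup\theta_{a_q}\in C^q(\fl,\tU_{k_c}).$$

\begin{prop} \label{arcs critical}
\hfill

\noindent{\em (1)} The map $\phi$ extends to a chain map
$\Omega^\bullet\to C^\bullet(\fl,\tU_{k_c})$ with the following property.
Given $n$ and $s$, there is an $n'$ such that $\phi(\alpha)$ takes values
in $I_n$ on $\fl_{\geq-s}$ whenever $\alpha$ vanishes in
$\Omega^\bullet_{n'}$.

\noindent{\em (2)} For each $n$ it induces a quasi-isomorphism
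$\phi_n:\Omega_n^\bullet\to C^\bullet(\fk,\fg;\BV_n)$. The spectral
sequence of the filtration by order on the latter complex degenerates at
$E_1$.
\end{prop}

\begin{proof}
Suppose that a monomial vanishes in $\Omega^\bullet_{n'}$. By the choice of
the total order, either it contains a factor $z_{i,w}$ with $w>n'(m_i+1)$,
or its \emph{last} factor $dz_{i,w}$ has $w\geq n'm_i$. Recall that $I_n$
is a left ideal and that the $S_{i,w}$ are central. The first and third
lines of \eqref{vanishing} now give the property in (1) for polynomial
forms, with $n'=2n+s+1$. So $\phi$ extends by continuity. The first and
second lines, with $n'=n$, show that $\phi_n$ is well defined. Its values
are relative cochains, because the $\theta_{i,w}$ are cocycles that vanish
on $\fg$.

Give $z_{i,w}$ order $m_i+1$, and $dz_{i,w}$ order $m_i$. Orders add and
symbols multiply in $\tU_{k_c}$, since an element of $\tU_{k_c}^{\leq a}$
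acts on a given vector of $\BV_n$ in the same way as any sufficiently close
element of $U_{k_c}^{\leq a}$. Thus $\phi_n$ is a filtered map, and
$\gr\phi_n$ is the algebra homomorphism with $z_{i,w}\mapsto P_{i,w}$ and
$dz_{i,w}\mapsto Q_{i,w}$. It is a quasi-isomorphism by Theorem~\ref{FGT}.
The filtrations are exhaustive and bounded below, so (2) follows.
\end{proof}

We now leave the critical level. Let $Z_n\subset\BV_n$ denote the space of
$\fk$-invariants.

\begin{thm} \label{arcs}
Let $k\in\BC\cup\{\infty\}$ be different from $k_c$.

\noindent{\em (1)} We have $H^q(\fk,\fg;\BV_n)=0$ for $q>0$, and
$$\gr Z_n=\BC[P_{i,w}:nm_i\leq w\leq n(m_i+1)].$$

\noindent{\em (2)} For $n'>2n$, the image of $Z_{n'}$ in $Z_n$ is
$\BC\cdot1$.
\end{thm}

\begin{proof}
Consider the spectral sequence of the filtration by order. Its term $E_1$
does not depend on $k$, and is given by Theorem~\ref{FGT}. Define an
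operator on $C^\bullet(\fk,\fg;\CO_n)$ by
$$(\delta c)(x_0,\dots,x_q)=\sum_j(-1)^j\,\partial_{x_j}
c(x_0,\dots,\widehat{x_j},\dots,x_q).$$
It is an odd derivation. We have $\delta P_{i,w}=Q_{i,w}$, and
$\delta^2=0$ because the $\partial_x$ commute.

For finite $k$, formula \eqref{action} shows that the differentials on
$E_1$ at the levels $k$ and $k_c$ differ by $(k-k_c)\delta$. The one at
$k_c$ is zero by Proposition~\ref{arcs critical}. Hence the one at $k$ is
$(k-k_c)\delta$. For $k=\infty$ it is $\delta$.

Up to a non-zero scalar in the differential, $E_1$ is therefore the tensor
product of the polynomial algebra in (1) with the de Rham complex of
$\BC[P_{i,w}:w<nm_i]$. By the Poincar\'e lemma, $E_2$ is the algebra in
(1). It lies in cohomological degree $0$, so there are no further
differentials. This proves (1).

The space $Z_{n'}$ is graded by weight. Let $z\in Z_{n'}$ be a non-scalar
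weight vector, and let $a\geq1$ be its exact order. Its symbol is a
non-zero element of degree $a$ of $\CO_{n'}$. By (1), this symbol is a
polynomial in functions $P_{i,w}$ which satisfy
$$w\geq n'm_i\geq\frac{n'}2\,(m_i+1)=\frac{n'}2\deg P_{i,w}.$$
So the weight of $z$ is at least $n'a/2>na$. By \eqref{bound}, the image
of $z$ in $\BV_n$ is zero.
\end{proof}

\section{Cohomology of the loop algebra} \label{s:loops}

\ssec{}

Fix Cartan and Borel subalgebras $\fh\subset\bar\fb\subset\fg$, and let
$\fb=\bar\fb\oplus\fl_{>0}$ be the Iwahori subalgebra. Let $e_j,f_j\in\fl$,
$0\leq j\leq r$, be the affine Chevalley generators. Let
$\alpha_j\in\fh^*$ be the root by which $\fh$ acts on $e_j$, so that
$\alpha_0$ is the negative of the highest root. The minimal parahoric
subalgebra $\fp_j=\fb\oplus\BC f_j$ is the semi-direct product of the
reductive algebra $\fm_j=\fh\oplus\BC e_j\oplus\BC f_j$ and a pro-nilpotent
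ideal $\fu_j$.

Call a topological $\fl$-module $M$ \emph{pro-integrable} if the following
holds for each $j$. There is a countable basis of neighborhoods of zero
formed by $\fp_j$-submodules $M'$, such that $M/M'$ is a sum of
finite-dimensional irreducible $\fm_j$-modules. The basis may depend on
$j$.

Let $W=\bigoplus_{q\geq0}W^q$, where each $W^q$ is the limit of a tower of
vector spaces, with the limit topology and the trivial action of $\fl$. A
\emph{family of cocycles} is a graded linear map
$\phi:W\to C^\bullet(\fl,M)$ with $d\circ\phi=0$, which is continuous in
the following sense. For all $q$, $s$ and every open subspace
$M'\subset M$, there is an open subspace $W'\subset W^q$ such that the
cochains in $\phi(W')$ take values in $M'$ on $\fl_{\geq-s}$.

Such a family defines, for $\fa=\fl$ and for $\fa=\fb$, a chain map
$$\Phi_\fa:C^\bullet(\fa,W)\to C^\bullet(\fa,M),$$
where the source is graded by total degree. This map is the cup product
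with $\phi$: for $c\in C^p(\fa,W^q)$,
$$\Phi_\fa(c)(x_1,\dots,x_{p+q})=\sum_{\sigma}\on{sgn}(\sigma)\,
\phi\bigl(c(x_{\sigma(1)},\dots,x_{\sigma(p)})\bigr)
(x_{\sigma(p+1)},\dots,x_{\sigma(p+q)}),$$
the sum being over the $(p,q)$-shuffles.

The next two statements will be proved in Sect.~\ref{s:proofs}.

\begin{thm} \label{criterion}
Let $M$ be pro-integrable, and let $\phi$ be a family of cocycles. If
$\Phi_\fb$ is a quasi-isomorphism, then so is $\Phi_\fl$.
\end{thm}

\begin{prop} \label{trivial}
There is an isomorphism of graded algebras
$H^\bullet(\fl,\BC)\simeq H^\bullet(LG,\BC)$. For $W$ as above, the natural
map $H^\bullet(\fl,\BC)\otimes W\to H^\bullet(\fl,W)$ is bijective.
\end{prop}

To apply them we need two lemmas.

\begin{lem} \label{proint}
The adjoint module $\tU_k$ is pro-integrable.
\end{lem}

\begin{proof}
The subalgebra $\fp_j$ is a $\BC[[t]]$-submodule of $\fl_{\geq-1}$. For
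$n\geq3$, the open ideal $\fa=t^n\fp_j$ of $\fp_j$ satisfies
$\omega(\fp_j,\fa)=0$. Hence $U_k\fa$ is stable under $\on{ad}(\fp_j)$, and
$\tU_k$ is the limit of the $\fp_j$-modules $U_k/U_k\fa$. In such a
quotient, the products of at most $a$ elements of $t^{-s}\fp_j$ span a
finite-dimensional $\fp_j$-submodule. These submodules exhaust the
quotient, and $\fh$ acts on them semi-simply.
\end{proof}

\begin{lem} \label{borel}
Let $N$ be a discrete $\fk$-module on which $\fg$ acts locally finitely.
Restriction and cup product give an isomorphism
$$H^\bullet(\fb,\BC)\otimes H^\bullet(\fk,\fg;N)\to H^\bullet(\fb,N).$$
\end{lem}

\begin{proof}
Consider the product map
$C^\bullet(\bar\fb,\BC)\otimes C^\bullet(\fk,\fg;N)\to C^\bullet(\fb,N)$,
where $\bar\fb$ is viewed as $\fb/\fl_{>0}$. Filter the source by the
degree in the first factor, and give the target the Hochschild-Serre
filtration for the ideal $\fl_{>0}$. On the terms $E_2$ we get the natural
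map
$$H^p(\bar\fb,\BC)\otimes H^q(\fl_{>0},N)^\fg\to
H^p\bigl(\bar\fb,H^q(\fl_{>0},N)\bigr).$$
It is bijective, since $H^\bullet(\bar\fb,V)=0$ for every non-trivial
finite-dimensional irreducible $\fg$-module $V$, by Kostant's theorem
\cite{Ko}. The case $N=\BC$ shows that
$H^\bullet(\bar\fb,\BC)=H^\bullet(\fb,\BC)$, and the lemma follows.
\end{proof}

\ssec{}

We can now prove Theorems \ref{main} and \ref{critical}. Take $M=\tU_k$.
If $k\neq k_c$, put $W=W_n=\BC$, and let $\phi$ be the inclusion of the
scalars. If $k=k_c$, put $W=\Omega^\bullet$ and $W_n=\Omega_n^\bullet$, and
let $\phi$ be the map of Sect.~\ref{cocycles}. It is a family of cocycles
by Proposition~\ref{arcs critical}(1).

In both cases $\Phi_\fb$ is the limit of a map of towers
$$C^\bullet(\fb,\BC)\otimes W_n\to C^\bullet(\fb,\BV_n).$$
By Lemma~\ref{borel}, the induced map on cohomology is obtained from
$W_n\to H^\bullet(\fk,\fg;\BV_n)$ by tensoring with $H^\bullet(\fb,\BC)$.
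At the critical level the cones are acyclic, by
Proposition~\ref{arcs critical}(2). At any other level, Theorem~\ref{arcs}
shows that their cohomology is $H^\bullet(\fb,\BC)\otimes(Z_n/\BC)$, and
that this system is essentially zero.

Thus $\Phi_\fb$ is a quasi-isomorphism. By Lemma~\ref{proint} and
Theorem~\ref{criterion}, so is $\Phi_\fl$. Using Propositions
\ref{trivial} and \ref{comparison}, we obtain
$$H^\bullet(LG,\BC)\otimes W\simeq H^\bullet(\fl,\tU_k)\simeq
\HH^\bullet(\CA_k).$$
For $k\neq k_c$ the first map is induced by $\BC\hookrightarrow\tU_k$, so
it is multiplicative. For $k=k_c$ it sends $c\otimes\alpha$ to
$c\cup\phi(\alpha)$, so it is linear over $H^\bullet(LG,\BC)\otimes\fZ$.
\qed

\section{Proof of Theorem \ref{criterion} and Proposition \ref{trivial}}
\label{s:proofs}

\ssec{}

For a topological $\fl$-module $M$, consider the Hochschild-Serre
filtration of $C^\bullet(\fl,M)$ attached to the subalgebra $\fb$. A
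$q$-cochain lies in $F^p$ if it vanishes whenever more than $q-p$ of its
arguments lie in $\fb$. The filtration is finite in each degree. Since
$\fl$ is the direct sum of $\fb$ and a discrete space, we have
\begin{equation} \label{HS}
\gr^pC^\bullet(\fl,M)=\varprojlim_s\ C^{\bullet-p}(\fb,E_{p,s}\otimes M),
\qquad E_{p,s}=\Lambda^p(\fl_{\geq-s}/\fb)^*,
\end{equation}
and the right-hand side is the limit of a tower.

For $\lambda\in\fh^*$, let $\BC_\lambda$ be the corresponding
one-dimensional $\fb$-module. Let $\mathcal E$ be the category of
finite-dimensional discrete $\fb$-modules whose composition factors have
the form $\BC_\lambda$ with $\lambda$ integral. It contains the modules
$E_{p,s}$.

\begin{lem} \label{rank one}
Let $M$ be pro-integrable. Let $F$ be a finite-dimensional irreducible
$\fm_j$-module, on which we let $\fu_j$ act by zero. Then
$H^\bullet(\fb,\BC_{\alpha_j/2}\otimes F\otimes M)=0$.
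\end{lem}

\begin{proof}
By \eqref{milnor}, we may replace $F\otimes M$ by a discrete $\fp_j$-module
$N$ which is a sum of finite-dimensional irreducible $\fm_j$-modules. Each
$H^q(\fu_j,N)$ is then also such a sum. By the Hochschild-Serre spectral
sequence for the ideal $\fu_j\subset\fb$, it is enough to show that
$$H^\bullet(\fh\oplus\BC e_j,\ \BC_{\alpha_j/2}\otimes V)=0$$
for every finite-dimensional irreducible $\fm_j$-module $V$.

The coroot $\alpha_j^\vee$ acts on $H^0(\BC e_j,V)$ by an integer $\geq0$,
and on $H^1(\BC e_j,V)$ by an integer $\leq-2$. The twist by
$\BC_{\alpha_j/2}$ adds $1$ to these numbers, so both become non-zero.
Hence the cohomology of $\fh$ with these coefficients vanishes.
\end{proof}

\ssec{}

Let us prove Theorem~\ref{criterion}. For $E\in\mathcal E$, the cup product
with $\phi|_\fb$ gives a chain map
$$\Phi_E:C^\bullet(\fb,E\otimes W)\to C^\bullet(\fb,E\otimes M).$$
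Call $E$ \emph{good} if $\Phi_E$ is a quasi-isomorphism. Both sides are
exact functors of $E$. So if two terms of a short exact sequence are good,
then so is the third.

We claim that $\BC_\lambda$ is good for every integral $\lambda$, and argue
by induction on $|\lambda|^2$. The case $\lambda=0$ is the hypothesis of
the theorem. Let $\lambda\neq0$. The coroots
$\alpha_0^\vee,\dots,\alpha_r^\vee$ span $\fh$ and satisfy a linear
relation with positive coefficients. Hence there is a $j$ such that
$$\langle\lambda,\alpha_j^\vee\rangle=b+1\quad\text{with }b\geq0 .$$
Let $F$ be the irreducible $\fm_j$-module of dimension $b+1$ on whose
$e_j$-invariant line $\fh$ acts by $\lambda-\alpha_j/2$. Put
$E=\BC_{\alpha_j/2}\otimes F$. By Lemma~\ref{rank one}, applied to $M$ and
to each $W^q$, both the source and the target of $\Phi_E$ are acyclic. Thus
$E$ is good.

Now $\BC_\lambda$ is a submodule of $E$. The composition factors of the
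quotient are the modules $\BC_{\lambda-c\alpha_j}$ with $1\leq c\leq b$,
and
$$|\lambda-c\alpha_j|^2=|\lambda|^2-c\,(b+1-c)\,|\alpha_j|^2<|\lambda|^2 .$$
The quotient is good by the induction hypothesis. Hence $\BC_\lambda$ is
good, as claimed.

It follows that every object of $\mathcal E$ is good. The map $\Phi_\fl$
preserves the Hochschild-Serre filtrations. Under \eqref{HS}, the map
$\gr^p\Phi_\fl$ is, up to sign, the limit of the maps $\Phi_{E_{p,s}}$. It
is a quasi-isomorphism by \eqref{milnor}. The filtrations are finite in
each degree, so $\Phi_\fl$ is a quasi-isomorphism.
\qed

\ssec{}

Let us prove Proposition~\ref{trivial}. We use two known results.

\smallskip

\noindent(a) The cohomology algebra of the abstract Lie algebra
$\fg[t,t^{-1}]$ is isomorphic to $H^\bullet(LG,\BC)$ (see \cite{Ku1}, and
\cite{Te,FGT} for arbitrary affine curves). In particular, each homology
group $H_q(\fg[t,t^{-1}])$ is finite-dimensional.

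\smallskip

\noindent(b) Each $H^q(\fl_{>0},\BC)$ is finite-dimensional \cite{GL}.

\smallskip

We may assume that $W=W^0$. By (a), it suffices to show that the
restriction map
\begin{equation} \label{restr}
H^q(\fl,W)\to\Hom_\BC\bigl(H_q(\fg[t,t^{-1}]),W\bigr)
\end{equation}
is bijective for each $q$.

Let $K_{\leq e}$ be the part of weight at most $e$ of the chain complex of
$\fg[t,t^{-1}]$. Any linear map from it to $W$, extended by zero in higher
weights, defines a continuous cochain on $\fl$. Hence we have a
decomposition of complexes
$$C^\bullet(\fl,W)=\Hom_\BC(K_{\leq e},W)\oplus C^\bullet_{>e},$$
where $C^\bullet_{>e}$ consists of the continuous cochains that vanish on
$K_{\leq e}$. For large $e$, the group $H^q$ of the first summand is the
right-hand side of \eqref{restr}. It remains to show that
$H^q(C^\bullet_{>e})=0$ for large $e$.

By (b), we can choose $e$ so that the homology of $t\fg[t]$ in degrees at
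most $q$ has weights at most $e$. Consider the summand of
$C^\bullet(\fb,\BC_\lambda)$ dual to the chains of weight $>e+e'$, where
$e'\geq0$. The Hochschild-Serre spectral sequence for the ideal $\fl_{>0}$
shows that it has no cohomology in degrees at most $q$, for any $\lambda$.

The $\fb$-module $E_{p,s}$ has a filtration by graded submodules with
one-dimensional quotients. Each quotient is dual to a vector of some weight
$-e'\leq0$. Hence the summand of $C^\bullet(\fb,E_{p,s})$ dual to the
chains of total weight $>e$ also has no cohomology in degrees at most $q$.
This remains true after tensoring with a discrete quotient of $W$. By
\eqref{HS} and \eqref{milnor}, it is true for every $\gr^pC^\bullet_{>e}$,
and therefore for $C^\bullet_{>e}$.
\qed

\section{Deformations and local systems} \label{s:appl}

\ssec{}

We first prove Corollary~\ref{low}(1). A continuous derivation of $\tU_k$
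is determined by its restriction to $\fl$, which is a continuous
$1$-cocycle. Conversely, such a cocycle extends to a derivation
$\xi:U_k\to\tU_k$. The formula $\xi(ux)=\xi(u)x+u\xi(x)$ shows that
$\xi(U_k\fl_{>n'})\subset I_n$ for $n'\gg n$, so $\xi$ extends to $\tU_k$.
Inner derivations correspond to coboundaries. Since $H^1(LG,\BC)=0$, the
assertion follows from Proposition~\ref{comparison} and Theorems
\ref{main} and \ref{critical}.
\qed

\ssec{}

Next we prove Corollary~\ref{low}(2). Put $R=\BC[\epsilon]/\epsilon^2$. By
\cite{LV2}, Theorem~8.17, and \cite{LV1}, Sect.~3, passing to injective
objects identifies the flat $R$-deformations of $\CA_k$ with those of the
linear category $\CI$. The latter are classified by $\HH^2(\CA_k)$. By
Theorem~\ref{main}, this space is a line. It is spanned by the class of
$\omega$, since the extension $\hat\fg$ does not split. So it suffices to
show that the category $\CA_{k+a\epsilon}$ of smooth
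$\hat\fg\otimes R$-modules of level $k+a\epsilon$ is a flat deformation
with class $\pm a[\omega]$.

The modules $\BV_n$ of level $k+a\epsilon$ are free over $R$. Hence, for an
injective $\tilde J\in\CA_{k+a\epsilon}$, the $R$-modules
$\tilde J^{\fl_{>n}}$ are injective. So is their union $\tilde J$, which is
therefore free over $R$. This is the required flatness.

For each $J\in\CI$, choose an injective lift $\tilde J$ and an $R$-linear
identification $\tilde J=J\otimes R$. Then $x\in\fl$ acts on $\tilde J$ by
$x+\epsilon\eta_J(x)$. Choose linearly a lift $f+\epsilon\gamma(f)$ of each
morphism $f$ of $\CI$. In the double complex of Sect.~\ref{s:hoch} we have
$\eta\in D^{0,1}$ and $\gamma\in D^{1,0}$. Let $d$ and $d_H$ be the
Chevalley and the Hochschild differentials.

The commutation relations in $\tilde J$ say that $d\eta=a\omega$. The fact
that the lifts are morphisms says that $d\gamma=\pm d_H\eta$. Finally, the
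cocycle of the deformation is
$$(g,f)\mapsto g\,\gamma(f)+\gamma(g)f-\gamma(gf),$$
which is $d_H\gamma$. These three identities show that this cocycle is
cohomologous to $\pm a\omega$ in $\on{Tot}D$. In view of \eqref{zigzag},
this is what we needed.
\qed

\ssec{}

Finally, we prove Theorem~\ref{locsys}. Let $\Conn$ be the ind-scheme of
connections $d+A\,dt$ with $A\in\fl$. It is the union of the
$G[[t]]$-stable affine schemes $\Conn_n=\on{Spec}\CO_n$. As in \cite{Ra},
$\LS_G$ is the quotient prestack $\Conn/G((t))$. For a prestack, the
complex $R\Gamma(-,\CO)$ is the homotopy limit of $\CO(S)$ over the affine
schemes $S$ mapping to it. It takes colimits of prestacks to limits, and is
unchanged by sheafification.

Put $\CY=\Conn/G[[t]]$. The complex $R\Gamma(\Conn_n/G[[t]],\CO)$ computes
the rational cohomology of $G[[t]]$ with coefficients in $\CO_n$, for the
gauge action. The group $G[[t]]$ is an extension of $G$ by a pro-unipotent
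group. By \cite{Ho}, this cohomology is therefore
$H^\bullet(\fk,\fg;\BV_n)$ at $k=\infty$. Theorem~\ref{arcs} now gives
$$R\Gamma(\CY,\CO)=R\varprojlim Z_n=\BC .$$

Any map from an affine scheme $S$ to $\LS_G$ lifts to $\Conn$. Hence the
sheafification of $S\times_{\LS_G}\CY$ is $S\times\on{Gr}_G$, where
$\on{Gr}_G$ is the affine Grassmannian. It has $e=|\pi_1(G)|$ connected
components. Each of them is an increasing union of Schubert varieties $X$,
and $R\Gamma(X,\CO)=\BC$ for all of these (see \cite{Fa} and \cite{Ku2},
Ch.~8). Consequently
$$B_S:=R\Gamma(S\times_{\LS_G}\CY,\CO)$$
lies in degree $0$. It is isomorphic to the $\CO(S)$-algebra
$\CO(S)^{\times e}$, and its formation commutes with base change.

The trace divided by $e$ is a retraction $B_S\to\CO(S)$, functorial in $S$.
The homotopy limit of the $B_S$ is $R\Gamma(\CY,\CO)$. Thus the pull-back
$$R\Gamma(\LS_G,\CO)\to R\Gamma(\CY,\CO)=\BC$$
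has a left inverse. It also sends $1$ to $1$, so it is an isomorphism.
\qed

\end{document}
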